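# Efficient Approximate Quantum Error Correction at the Hashing Bound via Private Channel Coding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit codes on $n$ qubits that correct adversarial errors on a fraction $p$ of the qubits, at any rate below the hashing bound $1-H(p)-p\log 3$. Encoding and decoding take polynomial time, no shared key is needed, and the error in diamond norm is at most $2^{-n^a}$ for any fixed $a<1$. The adversary is computationally unbounded and may choose each qubit after measuring those she has already taken. To our knowledge, this rate was previously attained only by codes without an efficient decoder. The construction resembles the two-layer approach to private channel coding of Sutter, Renes and Renner. It hides a short key inside the codeword, where the receiver can find it by gentle measurements and the adversary cannot.

## I. INTRODUCTION

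Suppose Alice sends a quantum message to Bob using $n$ qubits, and Eve may tamper with any $pn$ of them. If Bob has to recover the message exactly, the best rate known in general is the quantum Gilbert–Varshamov rate $1-h(2p)$, where
$$h(p):=H(p)+p\log 3,$$
and no positive rate is possible for $p>1/6$ [3, 4]. If Eve is replaced by independent depolarizing noise, Alice and Bob can reach the *hashing bound* $1-h(p)$, which is positive up to $p\approx0.189$ [2]. A small recovery error is enough to obtain this larger rate against Eve as well [6, 7]. However, the codes known to do so are unstructured, and no efficient decoder is known for them.

In this paper we attain the hashing bound against Eve with explicit codes and polynomial-time algorithms. Our construction has a parallel in the work of Sutter, Renes and Renner on key agreement and private channel coding [1]. Their scheme has two layers. The inner layer acts on short blocks and provides reliability, but leaks information. The outer layer acts across the blocks and removes the leak. We use a similar division of labor to keep the layout of a quantum code secret from Eve. Her errors are then spread evenly over short blocks, which Bob can decode by table lookup.

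Section II defines the problem and reviews earlier work. Section III presents the scheme and the main theorem. Section IV proves that the layout stays secret and that Bob nevertheless recovers it, together with the message. Section V discusses optimality and states two open problems.

## II. BACKGROUND AND CONTRIBUTIONS

### A. Notation and Definitions

Logarithms are to base 2, and $H$ is the binary entropy. The equation $h(p)=1$ has a solution $p_0\approx0.1893$, and we use that $p_0<0.19$.

Pauli operators are taken up to phase. The *weight* of a Pauli operator is the size of its support, and its *type* records how many of its factors are $X$, $Y$ and $Z$. For $p\le3/4$, at most $2^{h(p)b}$ Pauli operators on $b$ qubits have weight at most $pb$.

For a positive operator $Q$ and a set $B$ of qubits, let $Q^B$ be the average of $FQF^\dagger$ over all Pauli operators $F$ on $B$. Then $Q^B$ acts trivially on $B$. Since $Q$ is one of the $4^{|B|}$ terms in the average,
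$$Q\le4^{|B|}\,Q^B. \tag{1}$$

### B. Adversarial Errors

A *probe* is a procedure with a private quantum memory that takes transmitted qubits one at a time. In each round it applies an arbitrary quantum instrument to its memory and to the qubits it holds. The outcome either names the next qubit to take or ends the procedure. Its *budget* is the maximal number of qubits it takes.

A *transcript* $\tau$ is a possibly incomplete sequence of outcomes, and $S_\tau$ is the set of qubits held when its last outcome is produced. On input $\rho$, the transcript occurs with probability $\operatorname{tr}(M_\tau\rho_{S_\tau})$, for some positive operator $M_\tau$ on $S_\tau$.

A *$p$-attack* is a probe with budget $pn$ that finally returns one qubit in place of each qubit it took. After refining the outcomes, each complete transcript corresponds to a single Kraus operator $A_\tau$ acting on $S_\tau$, with $M_\tau=A_\tau^\dagger A_\tau$. Every channel acting on a fixed set of at most $pn$ qubits is a $p$-attack.

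A code is a pair of channels $(\mathrm{Enc},\mathrm{Dec})$, and its rate is the number of message qubits divided by $n$. Eve knows the code. Alice and Bob may toss private coins, but they share no randomness and have no other channel.

### C. Standard Ingredients

We use four published results.

*Ramanujan graphs* [17]. Let $D-1$ be a prime congruent to 1 modulo 4. There are polynomial-time constructible $D$-regular bipartite graphs with $N$ vertices on each side, no cycles of length less than six, and second singular value at most $2\sqrt{D-1}$. The available values of $N$ have consecutive ratios tending to one, by the prime number theorem in arithmetic progressions.

*Folded Reed–Solomon codes* [18, 19]. Let $\alpha$ generate the multiplicative group of a binary field of size $\Theta(\mu N)$, larger than $\mu N$. The $\mu$-folded code maps a polynomial $f$ to the $N$ symbols
$$w_c=\big(f(\alpha^{\mu(c-1)}),\dots,f(\alpha^{\mu c-1})\big),\qquad c=1,\dots,N.$$
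For constants $0<R_0<R_1<1$ there is a constant $\mu$ with the following property. Given any word, one can list in time $N^{O(1)}$ all $f$ of degree less than $R_0\mu N$ that agree with it in at least $R_1N$ symbols.

*Almost independent permutations* [20] (see also [12]). For $t\le n$, a seed of $O(t\log n)$ bits specifies in polynomial time a permutation of $n$ points such that the images of any $t$ points are within statistical distance $2^{-t}$ of a uniform tuple of distinct points.

*Quantum Reed–Solomon codes* [21]. For $4e<N\le2^k$, there is a stabilizer code with $N$ symbols of $k$ qubits each that encodes $N-4e$ symbols and corrects errors on any $e$ symbols. Encoding and decoding take polynomial time.

### D. Previous Work and Our Contributions

Crépeau, Gottesman and Smith showed that approximate codes can correct more errors than exact ones [5]. Bergamaschi, Golowich and Gunn made such codes efficient at rates approaching the quantum Singleton bound [8], but their alphabet grows as the bound is approached. Bergamaschi constructed efficient qubit codes of near-optimal rate for adversarial *erasures* [9].

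For adversarial *errors* on qubits, Leung and Smith reached the rate $1-h(p)$ with a short shared key [6]. Ma, Tan and Wright showed that Haar random codes reach it without a key [7]. These two results allow arbitrary linear combinations of low-weight errors, a larger class than ours, but neither gives an efficient decoder.

We obtain the rate $1-h(p)$ on qubits with no key and with polynomial-time construction, encoding and decoding. To our knowledge this is new for every $0<p<p_0$, even when Eve acts on a fixed unknown set of qubits. For $1/6<p<p_0$, our codes work where exact codes do not exist.

The approaches of [6, 8, 9] pass through list decoding, and efficient list decoding at capacity over a fixed alphabet is open even classically [10]. We do not list decode worst-case errors on the message. Instead we use the fact that Eve pays for looking at a qubit just as she pays for changing it.

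Several of our tools are borrowed or have precedents.

- Our two-layer route from leaky blocks to strong secrecy resembles that of [1]. We use it once for the message and once for the key. Polar transforms do not appear, because our noise is not independent.
- Scrambling errors by a secret permutation goes back to Lipton [11]. Hiding the seed in control blocks at secret positions, and masking the data by a pad of limited independence, are due to Guruswami and Smith [12] and were developed in [13, 14].
- Storing a key inside a quantum codeword appears in [5, 8], and testing a list of candidates gently appears in [9].
- Our control blocks are short wiretap codes in the spirit of [15, 16].

The new difficulty is that Bob cannot simply read the received word to look for control blocks, since this would destroy the message. Eve can also plant false control blocks. The main contribution is a search that overcomes both problems, together with its analysis against an adaptive Eve.

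## III. CODING SCHEME

The message is encoded into short *blocks*, whose positions are determined by a key $K$. Shares of $K$ are written into a few *sites*, chosen secretly from a public family of overlapping sites. Eve can cover only a small fraction $\eta$ of all sites well enough to read them. Bob tests a much larger fraction $\nu$. He can afford this because a test almost always leaves an unused site undisturbed, unless Eve has covered that site.

Fix $0<p<p_0$, $0<\varepsilon<1-h(p)$ and $0<a<1$. We choose the parameters in the following order.

1. Choose $\gamma>0$ such that $p':=p+3\gamma<p_0$ and $h(p')+2\gamma\le h(p)+\varepsilon/2$. Let $\kappa:=\gamma^2/16$.
2. Choose a power of two $\nu\le\kappa\gamma^2/8$. Choose a degree $D$ as in Section II C with $\eta:=1/(\gamma^2D)\le\nu/100$. Choose a power of two $\varphi\le\nu/(1000D^4)$.
3. Choose the folding parameter $\mu$ for $R_0=4\eta\varphi$ and $R_1=\nu\varphi/4$.
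4. Let $b:=\lceil C\log n\rceil$ and $s:=Db$, where the constant $C$ is sufficiently large in terms of all previous choices.
5. Let $r:=\lceil n^a\rceil$, $r':=r\lceil\log n\rceil^2$, $t:=(r'+1)b$ and $\delta:=n^{-r'}$.

Throughout, $n$ is sufficiently large. We assume that $n=Nb$ for an available graph size $N$. This can be arranged by leaving $o(n)$ qubits unused and increasing $p$ by an arbitrarily small amount. Note that $rs\le r'$, that $t\log n=o(N)$, and that $e^{-\Omega(N)}=O(\delta)$.

Divide the qubits into $N$ public *chunks* of size $b$, and identify these with one side of the Ramanujan graph. Each vertex on the other side defines a *site*, consisting of the $s$ qubits in its $D$ adjacent chunks, in a fixed order. Two sites *meet* if they are distinct and share a chunk. A site meets fewer than $D^2$ others, and it shares exactly one chunk with each of them.

The key is a uniformly random pair $K=(K_1,K_2)$ of $O(t\log n)$ bits.

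- $K_1$ selects an almost $t$-wise independent permutation. The images of $N$ consecutive intervals of length $b$ are the *blocks* of $K$.
- $K_2$ selects a Pauli operator $P_K$ on $n$ qubits, the *pad*, whose factors are uniform and $t$-wise independent. For this, evaluate a random polynomial of degree less than $t$ over a binary field of size $\Theta(n)$ and keep two bits of each value.

The inner layers use two short codes, which are constructed in Section III B.

**Lemma 1 (Block code).** *Let $k:=\lfloor(1-h(p')-2\gamma)b\rfloor$. There are a stabilizer code encoding $k$ qubits into $b$ qubits and a set $\mathcal D$ of Pauli operators with distinct syndromes such that the following hold.*

- *(B1) Every nonidentity Pauli operator of weight at most $p'b$ has a nonzero syndrome.*
- *(B2) In each type class of weight at most $p'b$, the fraction of operators outside $\mathcal D$ is at most $2^{-\gamma b}$.*
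- *(B3) The projector $Q$ onto the syndromes of $\mathcal D$ satisfies $2^{-b}\operatorname{tr}Q\le2^{-2\gamma b}$.*

Let $\Sigma$ be the alphabet of the folded Reed–Solomon code. Its elements are called *shares*. For large $C$ we have $|\Sigma|\le2^{s/50}$.

**Lemma 2 (Site code).** *There are a randomized encoder $w\mapsto X(w)\in\{0,1\}^s$ for $w\in\Sigma$ and a map $\operatorname{dec}:\{0,1\}^s\to\Sigma\cup\{\bot\}$ with the following properties. They hold for every $w$, every set $A$ of at most $0.19s$ coordinates, and all $z,z'\in\{0,1\}^A$.*

- *(S1) $\Pr[X(w)_A=z]$ lies between $(1-1/n)2^{-|A|}$ and $(1+1/n)2^{-|A|}$.*
- *(S2) Conditioned on $X(w)_A=z$, the word obtained by overwriting $X(w)_A$ with $z'$ is decoded to $w$ with probability at least $1-2/n$.*
- *(S3) Among the words $x$ with $x_A=z'$, the fraction with $\operatorname{dec}(x)\ne\bot$ is at most $2^{-s/50}$.*

A key $K'$ defines a projector on each of its blocks, namely $Q$ conjugated by the pad $P_{K'}$. We say that the block *passes* when this projector accepts. Let $T_{K'}$ be the projector onto the event that at most $2r'$ blocks of $K'$ fail to pass.

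> **Protocol 1: Encoding**
>
> **Step 1.** Alice draws $K$.
>
> **Step 2.** She encodes the message with the quantum Reed–Solomon code of length $N$ that corrects $2r'$ symbols. She encodes the $j$th symbol with the block code, places it on the $j$th block of $K$, and applies the pad $P_K$.
>
> **Step 3.** She draws a polynomial $f$ of degree less than $\mu\lceil3\eta\varphi N\rceil$. Its top $o(N)$ coefficients spell $K$, and the others are uniform. Its folded encoding assigns a share $w_c$ to each site $c$.
>
> **Step 4.** She *marks* each site independently with probability $\varphi$. A site is *active* if it is marked and meets no marked site. She discards the qubits of every active site $c$ and replaces them with the basis state $|X(w_c)\rangle$, using fresh randomness for each site.

> **Protocol 2: Decoding**
>
> **Step 1.** Bob selects each site to be *tested* independently with probability $\nu$. On each tested site $c$ he measures the function $\operatorname{dec}$, using the projectors $\sum_{x:\operatorname{dec}(x)=y}|x\rangle\langle x|$, and obtains $y_c$. For untested sites he sets $y_c=\bot$.
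>
> **Step 2.** He lists all polynomials of the degree used in Protocol 1 whose encodings agree with $y$ on at least $\nu\varphi N/2$ sites. Let $\mathcal L$ be the set of keys they spell.
>
> **Step 3.** He measures $\{T_{K'},1-T_{K'}\}$ for each $K'\in\mathcal L$ in turn, and stops at the first key that is accepted. If there is none, he outputs a fixed state.
>
> **Step 4.** Using the accepted key, he removes the pad and measures the syndrome of each block. He corrects by the element of $\mathcal D$ with that syndrome, or by any Pauli operator with that syndrome if $\mathcal D$ has none. He then decodes the quantum Reed–Solomon code.

Active sites are disjoint, and we write $W$ for their union. The polynomial $f$ has more than $2\mu\eta\varphi N$ uniform low-order coefficients. By interpolation,
$$\text{any }\lfloor2\eta\varphi N\rfloor\text{ shares are jointly uniform and independent of }K. \tag{2}$$

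### A. Rate, Reliability, and Efficiency

**Theorem 3.** *Let $0<p<p_0$, $0<\varepsilon<1-h(p)$ and $0<a<1$. For all sufficiently large $n$, Protocols 1 and 2 define a code on $n$ qubits that satisfies*
$$\begin{aligned}
&\text{Reliability:}&&\|\mathrm{Dec}\circ\mathcal A\circ\mathrm{Enc}-\mathrm{id}\|_\diamond\le2^{-n^a}\quad\text{for every $p$-attack }\mathcal A,\\
&\text{Rate:}&&R\ge1-H(p)-p\log3-\varepsilon.
\end{aligned}$$
*The encoder and decoder are quantum circuits of size $n^{O(1)}$, which can be constructed deterministically in time $n^{O(1)}$. The exponents depend on $p$ and $\varepsilon$.*

*Proof of rate and efficiency.* For large $C$ we have $2^k\ge N$, so the outer quantum code exists. The rate is
$$R=\frac{k(N-8r')}{Nb}=1-h(p')-2\gamma-o(1)\ge1-h(p)-\varepsilon.$$
Since $b,s=O(\log n)$, both short codes are described by tables of polynomial size. Step 2 of Protocol 2 takes polynomial time by Section II C, after $\bot$ is replaced with a fixed symbol and the resulting list is filtered. In particular, $\mathcal L$ has polynomial size.

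To measure $\operatorname{dec}$ or $T_{K'}$, Bob computes the relevant value coherently into an ancilla, copies it, and undoes the computation. All remaining operations are Clifford circuits or polynomial-time classical computations. Reliability is proved in Section IV. ∎

### B. Code Construction

Both short codes can be found by searching a family of polynomial size.

*Proof of Lemma 1.* Identify Pauli operators with $\mathbb F_{2^b}^2$ so that commutation is described by the trace of the determinant. The group $\mathrm{SL}_2(\mathbb F_{2^b})$ preserves this form and is transitive on nonzero vectors (cf. [22]). Apply a uniform group element to a fixed stabilizer with $b-k$ generators. A given nonidentity Pauli operator then has zero syndrome with probability at most $2^{k-b}$.

Let $\mathcal D$ consist of the operators of weight at most $p'b$ that share their syndrome with no other such operator. Each operator of weight at most $p'b$ lies outside $\mathcal D$ with probability at most $2^{h(p')b+k-b}\le2^{-2\gamma b}$. There are at most $(b+1)^3$ types. By Markov's inequality, (B2) fails with probability at most $(b+1)^32^{-\gamma b}<1$.

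The identity forms a type class by itself, so (B2) implies (B1). Property (B3) follows from $2^{-b}\operatorname{tr}Q=|\mathcal D|2^{k-b}$. We can try all group elements and check (B2) in time $2^{O(b)}$. ∎

*Proof of Lemma 2.* Let $\Omega$ be a set of size $2^{\lceil0.21s\rceil}$. Put $m=1000$ and $\xi=2^{-s/50}$, so that $\xi\le n^{-10}$ for large $C$. Assign a codeword to each pair in $\Sigma\times\Omega$ by evaluating a random polynomial of degree less than $2m$ over $\mathbb F_{2^s}$ at distinct points. The codewords are uniform and $2m$-wise independent.

The encoder chooses uniformly among the $|\Omega|$ codewords of $w$. Call two words *close* if their Hamming distance is at most $0.19s$. Let $\operatorname{dec}(x)=w$ if $x$ is close to a codeword of $w$ and to no codeword of another share. Otherwise let $\operatorname{dec}(x)=\bot$.

Fix $w,A,z,z'$, and put $M=|\Omega|2^{-|A|}\ge1/\xi$. For a word $X$, let $g(X)$ be the fraction of words $x$ with $x_A=z'$ that are close to $X$. At least $0.81s$ coordinates of $x$ are free, so Hoeffding's inequality gives $g(X)\le\xi^3$ for every $X$. For uniform $X$, the mean $\mathbb Eg(X)$ is the probability that $X$ is close to a fixed word. Since $H(0.19)<0.702$, we have
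$$|\Sigma|\,|\Omega|\,\mathbb Eg(X)\le2\cdot2^{(0.02+0.21+0.702-1)s}\le\xi^3.$$

For (S1), the number of codewords of $w$ with $X_A=z$ has mean $M$ and $m$th central moment $O(M^{m/2})$. It deviates from $M$ by more than $M/n$ with probability $O((n^2\xi)^{m/2})$.

For (S3), the fraction in question is at most $G=\sum g(X)$, where the sum is over all codewords. Expand $\mathbb EG^m$ and sum over one factor at a time. Codewords that do not occur in the other factors contribute at most $\xi^3$ in total, and repeated codewords contribute at most $m\xi^3$. Hence $\mathbb EG^m\le((m+1)\xi^3)^m$, and $\Pr[G>\xi]=O(\xi^{2m})$.

For (S2), let $Y$ count the pairs $(X,X')$ such that $X$ is a codeword of $w$ with $X_A=z$, $X'$ is a codeword of another share, and $X$ overwritten with $z'$ is close to $X'$. Expand $\mathbb EY^m$ in the same way. The contribution of one factor is at most

- $M\xi^3$ from pairs in which both codewords are new,
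- $mM\xi^3$ from pairs in which only $X$ is new,
- $m\xi^3$ from pairs in which only $X'$ is new, and
- $m^2$ from pairs in which neither is new.

The sum is at most $(m+1)^2M\xi$, so $\Pr[Y>M/n]=O((n\xi)^m)$. An overwritten codeword is always close to the original. Thus $Y\le M/n$ and (S1) together imply (S2).

Each failure probability is $O(\xi^{0.4m})=O(2^{-8s})$, and there are at most $2^{4s}$ choices of $(w,A,z,z')$. A suitable polynomial therefore exists. Exhaustive search finds one in time $2^{O(s)}$. ∎

## IV. SECRECY AND RELIABILITY

### A. Spreading of Errors

Given a set $S$ of qubits, call a site *heavy* if more than $(p+2\gamma)s$ of its qubits lie in $S$. Call a block *overloaded* if more than $p'b$ of its qubits lie in $S$.

**Lemma 4.** *Let $S$ and $U$ be fixed sets with $|S|\le(p+\gamma)n$ and $|U|\le\kappa n$. Let $E$ be a fixed Pauli operator of weight at most $pn$, supported outside $U$.*

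- *(a) At most $\eta N$ sites are heavy for $S$.*
- *(b) With probability at least $1-2\delta$ over $K_1$, at most $r'$ blocks are overloaded by $S$.*
- *(c) Call a block good if the restriction of $EF$ to it lies in $\mathcal D$ for every Pauli operator $F$ on $U$. With probability at least $1-2\delta$ over $K_1$, all but at most $r'$ blocks are good.*

*Proof.* (a) The densities of $S$ in the chunks have mean at most $p+\gamma$ and variance at most $1/4$. The density in a site is the average over its adjacent chunks. By the singular value bound, the site densities have the same mean and variance at most $1/D$. Chebyshev's inequality gives the claim.

(b) Fix $r'+1$ blocks, and suppose first that the permutation is uniform. Given the earlier ones among these blocks, each is a uniform ordered sample from the remaining $n-o(n)$ positions. By Hoeffding's inequality for sampling without replacement, it is overloaded with conditional probability at most $n^{-2}$, for large $C$. For the actual permutation, a union bound gives a failure probability of at most
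$$N^{r'+1}\big(n^{-2(r'+1)}+2^{-t}\big)\le2\delta.$$

(c) By the same argument, it suffices to show that a sampled block is good with conditional probability at least $1-n^{-2}$. Except with probability $e^{-\Omega(\gamma^2b)}$, the block has at most $(p+\gamma)b$ positions in the support of $E$ and at most $\gamma b/4$ positions in $U$.

Condition on such values for the number of positions in $U$ and for the numbers of $X$, $Y$ and $Z$ factors of $E$ in the block. Choose $F$ uniformly at random. The restriction of $EF$ has weight at most $p'b$, and its distribution is invariant under permutations of the block. By (B2), it lies outside $\mathcal D$ with probability at most $2^{-\gamma b}$.

If some $F$ leads outside $\mathcal D$, then a uniform $F$ does so with probability at least $4^{-\gamma b/4}$. The probability that some $F$ leads outside $\mathcal D$ is therefore at most $2^{-\gamma b/2}$. ∎

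### B. Secrecy

Lemma 4 concerns fixed sets, whereas Eve chooses her set after looking at the codeword. We therefore compare the real experiment with an *ideal* one.

In the ideal experiment, $K_1$ and the marks are drawn as before, but each qubit requested by the probe is delivered in a computational basis state. The bit is normally fresh and uniform. The exception is a position in an active site that is heavy for the set taken so far, this position included. That bit is drawn from the distribution of $X(w)$ for uniform $w$, conditioned on the bits of this site already delivered. The conditioning is well defined by (S1).

For given marks, the order of requests in a transcript $\tau$ determines a diagonal state $\sigma_\tau$ on $S_\tau$. The ideal probability of $\tau$ is $\operatorname{tr}(M_\tau\sigma_\tau)$. Two properties will be used repeatedly:

- $\sigma_\tau$ does not depend on $K_1$.
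- In $\sigma_\tau$, the qubits outside $W$ are maximally mixed and independent of all others.

Call a set of qubits *safe* if it overloads at most $r'$ blocks and makes at most $2\eta\varphi N$ active sites heavy. Subsets of safe sets are safe.

**Proposition 5.** *Consider any message state and any probe with budget $(p+\gamma)n$. Let $\rho$ be the encoded state, conditioned on $K_1$ and the marks.*

- *(a) If $S_\tau$ is safe, then $\rho_{S_\tau}\le2\sigma_\tau$.*
- *(b) The probe takes an unsafe set with probability $O(\delta)$.*
- *(c) For every event determined by $K_1$, the marks and the transcript,*
$$\Pr\nolimits_{\rm real}\le2\Pr\nolimits_{\rm ideal}+O(\delta).$$

*Proof.* (a) Write $S=S_\tau$. Given $K$ and the shares, the state on $S$ is a tensor product of a state on $S\setminus W$ and one diagonal state for each active site.

On an active site that is not heavy, (S1) bounds the diagonal state by $1+1/n$ times the maximally mixed state, whatever the share. Apply this bound to all such sites. The resulting expression depends on the shares only through the heavy active sites. By (2), those shares are uniform and independent of $K$. We may therefore average over them and over $K_2$ separately.

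The average over $K_2$ makes $S\setminus W$ maximally mixed. To see this, let $G$ be a nonidentity Pauli operator supported on $S\setminus W$. If $G$ acts nontrivially on a block that is not overloaded, its restriction to that block has nonzero syndrome by (B1). Its expectation is then zero for every pad. Otherwise $G$ is supported on at most $r'b\le t$ qubits, and its expectation vanishes after averaging over the pad.

It remains to compare with $\sigma_\tau$ on a heavy active site. Our upper bound carries the marginal of $X(w)$ for uniform $w$. The state $\sigma_\tau$ carries the same distribution, except that the bits delivered before the site became heavy are exactly uniform. By (S1), the first distribution is at most $1+1/n$ times the second. Altogether,
$$\rho_S\le(1+1/n)^N\sigma_\tau\le2\sigma_\tau.$$

(b) Consider the ideal experiment first. The transcript is independent of $K_1$. By Lemma 4(b), more than $r'$ blocks are overloaded with probability at most $2\delta$.

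The marks can be revealed as they are needed. When a site becomes heavy, reveal its mark. If it is marked, also reveal the marks of all sites that it meets. This information suffices to run the ideal experiment. A site whose mark was revealed before it became heavy meets a marked site, so it is not active. Every other site is marked with conditional probability $\varphi$ at the moment it becomes heavy.

By Lemma 4(a), at most $\eta N$ sites ever become heavy. The number of heavy active sites is thus stochastically dominated by a binomial variable with mean at most $\eta\varphi N$. It exceeds $2\eta\varphi N$ with probability $e^{-\Omega(N)}$. So the ideal probability of an unsafe set is $O(\delta)$.

For the real experiment, sum over the transcripts $\tau$ for which $S_\tau$ is safe and the last outcome names a qubit that makes the set unsafe. These transcripts are mutually exclusive. By (a), each has real probability at most twice its ideal probability.

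(c) Apply (a) to the complete transcripts with safe sets, and (b) to the rest. ∎

### C. Recovering the Key

From now on, fix a $p$-attack and a pure state $\psi$ of the message and a reference system. We purify the experiment by keeping all coins and outcomes in orthogonal registers, and by retaining Alice's discarded qubits. A *branch* is a value of these classical registers.

Let $S$ be the set taken by Eve. The word "heavy" now refers to this set. Call a site *crowded* if it meets at least two marked sites. Call a tested site *quiet* if it is not heavy, not active and not crowded. Let $U$ be the union of $W$, the crowded sites and the tested heavy sites.

A run is *typical* if it has

- at most $2\varphi N$ marked sites,
- at most $\nu\varphi N/100$ crowded sites,
- at least $0.9\nu\varphi N$ tested active sites, and
- at most $2\nu\eta N$ tested heavy sites.

A given site is crowded with probability at most $\varphi^2D^4/2\le\nu\varphi/2000$. It is active with probability at least $0.99\varphi$. Each mark or test coin affects the first three counts by at most $D^2$. For the last count, Bob's coins are independent of $S$, and there are at most $\eta N$ heavy sites. By the bounded differences inequality, a run is typical with probability $1-e^{-\Omega(N)}$. In a typical run,
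$$|U|\le\big(2\varphi+\nu\varphi/100+2\nu\eta\big)Dn\le\kappa n. \tag{3}$$

All measurements in Step 1 of Protocol 2 are diagonal in the computational basis, so their order is immaterial. For the analysis, we measure the heavy sites first, then the other sites that are not quiet, and the quiet sites last. Let $\Psi_0$ be the global state just before the quiet sites are measured, and let $\Psi$ be the state afterwards.

Measuring a quiet site $c$ is the isometry $1+\Delta_c$, acting on the site and on a record initialized to $|\bot\rangle$, where
$$\Delta_c=\sum_{x:\operatorname{dec}(x)\ne\bot}|x\rangle\langle x|\otimes\big(|\operatorname{dec}(x)\rangle-|\bot\rangle\big)\langle\bot|.$$
On branches where $c$ is not quiet we set $\Delta_c=0$. For a set $J$ of sites, put $\Delta_J=\prod_{c\in J}\Delta_c$. The next lemma shows that the quiet sites are hardly disturbed. Its proof uses a fault-path expansion, as in [23].

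**Lemma 6.** *We have*
$$\Big\|\Psi-\sum_{|J|\le r}\Delta_J\Psi_0\Big\|=O(n^{-4r})\qquad\text{and}\qquad\sum_{|J|\le r}\|\Delta_J\|\le n^r.$$

*Proof.* The second claim follows from $\|\Delta_c\|\le\sqrt2$ and $1+\sqrt2N\le n$. For the first, order the sites and group the terms of the product by their first $r+1$ factors $\Delta_c$:
$$\prod_c(1+\Delta_c)=\sum_{|J|\le r}\Delta_J+\sum_{|J|=r+1}\ \prod_{c>\max J}(1+\Delta_c)\,\Delta_J.$$
The products over $c>\max J$ act as isometries. Moreover, $\|\Delta_J\Psi_0\|^2=2^{|J|}q_J$, where $q_J$ is the probability that all sites in $J$ are quiet and return a share.

Fix $J$ of size $r+1$. It contains a set $J'$ of at least $(r+1)/D^2$ pairwise disjoint sites. Consider the probe that runs the attack, tosses Bob's coins, takes all qubits of $J'$, and measures them in the computational basis. Its budget is at most $(p+\gamma)n$.

A quiet site meets at most one active site. It therefore has at most $(p+2\gamma)s+b\le0.19s$ qubits in $S\cup W$. In the ideal experiment, its other bits are uniform and independent of the results on $S\cup W$. By (S3), each quiet site in $J'$ returns a share with conditional probability at most $2^{-s/50}$, independently of the others. Proposition 5(c) gives
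$$q_J\le2\cdot2^{-s(r+1)/(50D^2)}+O(\delta)=O(n^{-10(r+1)})$$
for large $C$. The remainder has norm at most $(\sqrt2N)^{r+1}\,O(n^{-5(r+1)})=O(n^{-4r})$. ∎

Bob's list may contain false keys. We next show that all of them can be computed from the heavy sites alone, and hence by a probe. Let $\mathcal L^*$ be the set of keys spelled by polynomials whose encodings agree with $y$ on at least $\nu\varphi N/4$ *heavy* sites. By Section II C, we have $|\mathcal L^*|\le\Lambda$ for some $\Lambda=n^{O(1)}$.

**Lemma 7.** *Except with probability $O(n^{-8r})$, the run is typical and*
$$K\in\mathcal L\subseteq\mathcal L^*\cup\{K\}.$$

*Proof.* We exclude four events.

1. The run is not typical.
2. The set $S$ is unsafe.
3. More than $r$ quiet sites return a share.
4. More than $\nu\varphi N/100$ tested active sites that are not heavy have $y_c\ne w_c$.

The first two have probability $O(\delta)$. The third has probability $O(n^{-8r})$ by Lemma 6, since the truncated sum has at most $r$ quiet records different from $\bot$.

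For the fourth, note that $y$ is distributed as if Bob had measured all qubits in the computational basis and then applied $\operatorname{dec}$. Condition on $K$, the shares, the marks, Eve's transcript, the bits Alice wrote on $S\cap W$, and Bob's results on $S$. The transcript and these results depend on the site codewords only through their restrictions to $S$. The codewords therefore remain independent, each conditioned on its own restriction. By (S2), each active site that is not heavy is decoded incorrectly with probability at most $2/n$. The fourth event thus has probability $e^{-\Omega(N)}$.

Outside these events, $f$ agrees with $y$ on at least
$$(0.9\nu-2\eta-0.01\nu)\varphi N\ge\nu\varphi N/2$$
sites. Hence $K\in\mathcal L$.

Let $f'\ne f$ be another listed polynomial. Its encoding agrees with that of $f$ on at most $\lceil3\eta\varphi N\rceil\le0.04\nu\varphi N$ sites. Any further agreement with $y$ on a site that is not heavy occurs on an incorrectly decoded active site, a crowded site, or a quiet site. There are at most $0.02\nu\varphi N+r$ such agreements. At least $\nu\varphi N/4$ agreements of $f'$ with $y$ therefore lie on heavy sites, so its key belongs to $\mathcal L^*$. ∎

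Let $K^1,K^2,\dots$ enumerate $\mathcal L^*$ in lexicographic order, and set $T_{K^j}=0$ for $j>|\mathcal L^*|$. Let $\Pi_{\rm typ}$ project onto the typical branches.

**Lemma 8.** *For every $j\le\Lambda$, we have $\|\Pi_{\rm typ}T_{K^j}\Psi\|=O(n^{-4r})$.*

*Proof.* Let $T^+$ be the projector onto the event that at most $3r'$ blocks of $K^j$ fail to pass, with $T^+=0$ if $K^j$ does not exist. For $|J|\le r$, the operator $\Delta_J$ touches at most $rs\le r'$ blocks of $K^j$, and it does not change the records that determine $K^j$. Hence $T_{K^j}\Delta_J=T_{K^j}\Delta_JT^+$. By Lemma 6, it suffices to prove
$$\|\Pi_{\rm typ}T^+\Psi_0\|^2=O(\delta). \tag{4}$$

Consider the following probe.

1. It runs the attack and tosses Bob's coins. It stops if more than $2\nu\eta N$ heavy sites are tested.
2. It takes the tested heavy sites, measures them as Bob does, and computes $K^j$, stopping if there is no such key.
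3. It takes the first $\lceil\gamma N/4\rceil$ blocks of $K^j$ that have at most $p'b$ qubits in $S$. We call these blocks *chosen*.

Enough blocks are available, because the fraction with more than $p'b$ qubits in $S$ is at most $p/p'\le1-3\gamma$. The budget is at most $(p+\gamma)n$. By Proposition 5(b), the branches on which the probe's final set is unsafe have total probability $O(\delta)$. We now restrict to typical branches with a safe final set.

Call a chosen block *clean* if it has at most $\gamma b/2$ qubits in $U$. By (3), at most $2\kappa N/\gamma=\gamma N/8$ blocks are not clean. If $T^+$ accepts, then some set $\mathcal J$ of $\ell:=\lceil\gamma N/16\rceil$ clean chosen blocks all pass. As the block tests commute, $T^+\le\sum_{\mathcal J}Q_{\mathcal J}$, where $Q_{\mathcal J}$ is the product of the tests in $\mathcal J$. The sum has at most $2^N$ terms.

Let $B$ be the part of $U$ inside the blocks of $\mathcal J$. By (1),
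$$Q_{\mathcal J}\le2^{\gamma b\ell}\,Q_{\mathcal J}^B.$$
The operator $Q_{\mathcal J}^B$ acts trivially on $U$. Its expectation is therefore unaffected by the measurements of active and crowded sites, and we may evaluate it in the state produced by the probe. By Proposition 5(a), replacing the real input of the probe with the ideal one costs at most a factor of two.

In the ideal experiment, the qubits of the chosen blocks outside $S\cup U$ are untouched, maximally mixed and independent of everything else. In each block of $\mathcal J$, we may thus replace the test by its normalized partial trace over all qubits outside $S\setminus U$. At most $p'b$ qubits remain.

The test is a linear combination of stabilizer elements, and by (B1) only the identity survives this partial trace. The result is the scalar $2^{-b}\operatorname{tr}Q$, which is at most $2^{-2\gamma b}$ by (B3). Summing over branches, whose ideal probabilities add up to at most one, and over $\mathcal J$, we obtain
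$$\|\Pi_{\rm typ}T^+\Psi_0\|^2\le O(\delta)+2^{N+1}\,2^{\gamma b\ell}\,2^{-2\gamma b\ell}\le O(\delta)+2^{N+1-\gamma^2n/16}.$$
Since $N=o(n)$, this proves (4). ∎

### D. Recovering the Message

Let $\psi_K$ be the state after Step 2 of Protocol 1, including the reference system. Call a Pauli operator $G$ *correctable* if its restrictions to all but at most $2r'$ blocks of $K$ lie in $\mathcal D$. Let $\mathcal V$ be the space of vectors that, on each branch, have the form
$$\sum_{G\text{ correctable}}G\psi_K\otimes v_G,$$
where the $v_G$ are arbitrary vectors on all other registers.

The projector $T_K$ fixes every vector in $\mathcal V$. Step 4 of Protocol 2, run with the true key and viewed as an isometry, maps each such $G\psi_K$ to $\psi$ tensored with another vector. Indeed, the block decoder leaves Pauli errors on at most $2r'$ symbols, and the outer code corrects these. By linearity, Step 4 maps every vector of $\mathcal V$ to a vector of the form $\psi\otimes v$.

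**Lemma 9.** *The state $\Psi$ is within distance $O(n^{-4r})$ of $\mathcal V$.*

*Proof.* On each branch, expand Eve's Kraus operator as
$$A_\tau=\sum_EE\otimes A_{\tau,E},$$
where $E$ ranges over the Pauli operators on $S\setminus U$ and $A_{\tau,E}$ acts on $S\cap U$. Call $E$ *bad* if more than $r'$ blocks fail to be good in the sense of Lemma 4(c). Let $A_\tau^{\rm bad}$ be the sum of the terms with bad $E$. On branches that are not typical, or on which $S$ is unsafe, put $A_\tau^{\rm bad}=A_\tau$ instead. These latter branches have total probability $O(\delta)$.

On the remaining branches, fix $K_1$, the marks and Bob's coins. The state $\sigma_\tau$ is maximally mixed on $S\setminus U$ and independent of its other qubits. Proposition 5(a) and the orthogonality of Pauli operators give
$$\operatorname{tr}\big(A_\tau^{{\rm bad}\,\dagger}A_\tau^{\rm bad}\rho_S\big)\le2\sum_{E\text{ bad}}q(\tau,E),\qquad q(\tau,E):=\operatorname{tr}\big((1\otimes A_{\tau,E}^\dagger A_{\tau,E})\,\sigma_\tau\big).$$
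Summing $q(\tau,E)$ over all $E$ gives the ideal probability of $\tau$. Hence $q$ is a probability distribution on the pairs $(\tau,E)$. Neither $q$ nor $U$ depends on $K_1$. By (3) and Lemma 4(c), each pair on a typical branch is bad with probability at most $2\delta$ over $K_1$.

It follows that the part of the global state produced by the operators $A_\tau^{\rm bad}$ has norm $O(\sqrt\delta)$. The measurements leading to $\Psi_0$ preserve this norm. By Lemma 6, this part contributes at most $n^r\,O(\sqrt\delta)=O(n^{-4r})$ to $\sum_{|J|\le r}\Delta_J\Psi_0$.

Now consider the remaining part. Alice's replacement of the active sites, the operators $A_{\tau,E}$, and Bob's measurements of sites that are not quiet all act within $U$. Each $\Delta_J$ acts on at most $rs\le r'$ further qubits. Expanding these operations in the Pauli basis gives terms $EFF'\psi_K\otimes v$, where $E$ is not bad, $F$ is supported on $U$, and $F'$ has weight at most $r'$.

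By the definition of a good block, each such $EFF'$ is correctable. This holds for every $F$, so it does not matter that the operations on $U$ depend on the key. The remaining part therefore lies in $\mathcal V$, and Lemma 6 completes the proof. ∎

*Proof of reliability in Theorem 3.* By Lemma 7, we may discard the branches outside the event stated there, changing $\Psi$ by $O(n^{-4r})$ in norm. This restriction preserves $\mathcal V$. On each remaining branch, Bob's list consists of $K$ and of keys from $\mathcal L^*$.

We modify Step 3 in the order in which the tests occur. Replace each test of a false key by the operation that records a rejection and does nothing else. Replace the test of $K$ by the operation that records an acceptance.

Let $\Phi$ be the component of $\Psi$ on one branch. Replacing the test of a false key $K'$ changes the final vector by at most $\sqrt2\,\|T_{K'}\Phi\|$. Replacing the test of $K$ changes it by at most $\sqrt2\,\|(1-T_K)\Phi\|$. The branches are orthogonal, so by Minkowski's inequality the total change is at most
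$$\sqrt2\sum_{j\le\Lambda}\|\Pi_{\rm typ}T_{K^j}\Psi\|+\sqrt2\,\|(1-T_K)\Psi\|=O(\Lambda n^{-4r}).$$
Here we used Lemmas 8 and 9.

The modified decoder always runs Step 4 with the true key. By Lemma 9, its output is within $O(n^{-4r})$ of a vector $\psi\otimes v$. The actual state of the message and reference is therefore within trace norm $O(\Lambda n^{-4r})$ of $\psi$, uniformly in $\psi$ and in the attack. Since $\Lambda=n^{O(1)}$ and $r\ge n^a$, this is at most $2^{-n^a}$ for large $n$. ∎

## V. DISCUSSION

### A. Optimality of the Rate

For $q<p$, independent depolarizing noise with error probability $q$ is exponentially close to a $p$-attack. Every achievable rate against $p$-attacks is therefore at most the quantum capacity of that channel. This capacity is $1-h(q)+O(q^2\log(1/q))$ for small $q$ [24]. The rate in Theorem 3 is thus optimal up to $O(p^2\log(1/p))$, even among inefficient codes.

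Degenerate codes can exceed the hashing bound for depolarizing noise [25]. They do not fit our proof, because (B1) excludes low-weight stabilizers, which Eve could use to learn the layout.

**Question 1.** Does the capacity against $p$-attacks equal the quantum capacity of the depolarizing channel?

### B. More General Errors

The codes of [6, 7] tolerate every channel whose Kraus operators are linear combinations of Pauli operators of weight at most $pn$. Theorem 3 does not cover all such channels. Proposition 5 stops Eve at the first moment her set becomes unsafe, and a general channel of this kind need not be built from successive steps.

**Question 2.** Can the hashing bound be attained in polynomial time for this larger class of errors?

### C. Conclusion

Adversarial errors on qubits can be corrected at the hashing bound by explicit polynomial-time codes, without a shared key and against an adaptive adversary of unlimited computational power. The layering that gives strong secrecy in private channel coding here serves to give reliability: because Eve cannot learn how the code is laid out, she cannot concentrate her errors. We have not optimized the degree of the polynomial, which grows as the rate approaches the bound.

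## REFERENCES

[1] D. Sutter, J. M. Renes and R. Renner, "Efficient one-way secret-key agreement and private channel coding via polarization," arXiv preprint (2013).

[2] C. H. Bennett, D. P. DiVincenzo, J. A. Smolin and W. K. Wootters, "Mixed-state entanglement and quantum error correction," Phys. Rev. A 54 (1996).

[3] A. R. Calderbank, E. M. Rains, P. W. Shor and N. J. A. Sloane, "Quantum error correction and orthogonal geometry," Phys. Rev. Lett. 78 (1997).

[4] E. M. Rains, "Quantum shadow enumerators," IEEE Trans. Inf. Theory 45 (1999).

[5] C. Crépeau, D. Gottesman and A. Smith, "Approximate quantum error-correcting codes and secret sharing schemes," EUROCRYPT (2005).

[6] D. Leung and G. Smith, "Communicating over adversarial quantum channels using quantum list codes," IEEE Trans. Inf. Theory 54 (2008).

[7] F. Ma, X. Tan and J. Wright, "Haar random codes attain the quantum Hamming bound, approximately," arXiv preprint (2025).

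[8] T. Bergamaschi, L. Golowich and S. Gunn, "Approaching the quantum Singleton bound with approximate error correction," STOC (2024).

[9] T. Bergamaschi, "Pauli manipulation detection codes and applications to quantum communication over adversarial channels," EUROCRYPT (2024).

[10] M. Kumar and N. Ron-Zewi, "Advances in list decoding of polynomial codes," arXiv:2603.03841 (2026).

[11] R. J. Lipton, "A new approach to information theory," STACS (1994).

[12] V. Guruswami and A. Smith, "Optimal rate code constructions for computationally simple channels," J. ACM 63 (2016).

[13] S. Kopparty, R. Shaltiel and J. Silbak, "Quasilinear time list-decodable codes for space bounded channels," FOCS (2019).

[14] R. Shaltiel and J. Silbak, "Explicit uniquely decodable codes for space bounded channels that achieve list-decoding capacity," STOC (2021).

[15] L. H. Ozarow and A. D. Wyner, "Wire-tap channel II," AT&T Bell Lab. Tech. J. 63 (1984).

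[16] B. K. Dey, S. Jaggi and M. Langberg, "Sufficiently myopic adversaries are blind," IEEE Trans. Inf. Theory 65 (2019).

[17] A. Lubotzky, R. Phillips and P. Sarnak, "Ramanujan graphs," Combinatorica 8 (1988).

[18] V. Guruswami and A. Rudra, "Explicit codes achieving list decoding capacity: error-correction with optimal redundancy," IEEE Trans. Inf. Theory 54 (2008).

[19] V. Guruswami and C. Wang, "Linear-algebraic list decoding for variants of Reed–Solomon codes," IEEE Trans. Inf. Theory 59 (2013).

[20] E. Kaplan, M. Naor and O. Reingold, "Derandomized constructions of $k$-wise (almost) independent permutations," Algorithmica 55 (2009).

[21] M. Grassl, W. Geiselmann and T. Beth, "Quantum Reed–Solomon codes," AAECC (1999).

[22] H. F. Chau, "Unconditionally secure key distribution in higher dimensions by depolarization," IEEE Trans. Inf. Theory 51 (2005).

[23] P. Aliferis, D. Gottesman and J. Preskill, "Quantum accuracy threshold for concatenated distance-3 codes," Quantum Inf. Comput. 6 (2006).

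[24] F. Leditzky, D. Leung and G. Smith, "Quantum and private capacities of low-noise channels," Phys. Rev. Lett. 120 (2018).

[25] D. P. DiVincenzo, P. W. Shor and J. A. Smolin, "Quantum-channel capacity of very noisy channels," Phys. Rev. A 57 (1998).
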